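\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\begin{document}

\def\R{{\mathbb R}}
\def\Rm{\mathrm{Rm}}
\def\cA{{\cal A}}
\def\cB{{\cal B}}
\def\cC{{\cal C}}
\def\cP{{\cal P}}
\def\cS{{\cal S}}

\title{The $G_2$-structures of cohomogeneity two and a complete
Riemannian metric with $G_2$-holonomy on $\R^7$.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We reduce the equations for a class of parallel $SO(4)$-invariant
$G_2$-structures to the maximal surface equation in a
three-dimensional Lorentzian space. Using this reduction we construct
a complete metric with holonomy $G_2$ on $\R^7$. It has Euclidean
volume growth, and its tangent cone at infinity is the product of a
line and the conifold.
\end{abstract}

\sloppy

\section{Introduction.}

Bryant and Salamon \cite{BS} found the first complete metrics with
holonomy $G_2$, on vector bundles over $S^3$, $S^4$ and
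${\mathbb C}P^2$. Many other examples are now known
\cite{FHN1,FHN2,FHN3}, but to our knowledge all of them live on
non-contractible manifolds. This makes $G_2$ an exception in Berger's
list. Every other group of the list is the holonomy group of a
complete metric on a Euclidean space. For $SO(n)$, $U(n)$ and
$Sp(n)Sp(1)$ one takes the hyperbolic spaces, for $Sp(n)$ the
Taubian--Calabi metrics \cite{GRG}, for $Spin(7)$ the metric
${\mathbb A}_8$ of \cite{CGLP}, and for $SU(n)$, $n\ge3$, the metrics
of \cite{Li,CR,Sz}.

Here we settle the remaining case. Our ansatz shares a feature with that of Bazaikin
and Malkovich \cite{BM}. They split the horizontal space of an orbit
into two planes and give the planes different sizes. The difference is
the coefficient of a closed primitive $(1,1)$-form. In \cite{BM} it is
a constant, and varying it changes the holonomy group. We use an analogous
splitting on the link $N=S^2\times S^3$ of the conifold, but let it
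vary over a surface $\Sigma$. More precisely, on $\Sigma\times N$ we
consider metrics
$$
g_\Sigma+y^2\theta^2+\lambda\big[(n_0+n_1)(a_1^2+a_2^2)
+(n_0-n_1)(b_1^2+b_2^2)-2n_2(a_1b_1+a_2b_2)\big], \eqno{(*)}
$$
where $\theta,a_i,b_i$ form a coframe on $N$ and the coefficients are
functions on $\Sigma$. The function $n_1$ measures the splitting.

\vskip0.2cm
{\bf Theorem 1.} {\it There is a complete Riemannian metric on $\R^7$
with holonomy group $G_2$. It is invariant under an action of $SO(4)$,
has the form $(*)$ on the principal orbits, and has Euclidean volume
growth. Its only tangent cone at infinity is $\R\times C(N)$, where
$C(N)$ is the conifold $\{z_1^2+\dots+z_4^2=0\}$ with its Ricci-flat
cone metric.}
\vskip0.2cm

The cross-section of this cone is singular, so the metric is not
asymptotically conical. In this respect it is a $G_2$-analogue of the
Calabi--Yau metrics of \cite{Li,CR,Sz}.

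When $n_1>0$, the parallelness of the $G_2$-structure becomes one
equation for one function $\rho(u,\nu)$:
$$
\partial_u\Big(\frac{\rho_u}{\nu^{1/3}W}\Big)
+\rho\,\partial_\nu\Big(\frac{\rho\rho_\nu}{\nu^{1/3}W}\Big)=0,
\qquad W^2=1-\rho_u^2-\rho^2\rho_\nu^2 . \eqno{(**)}
$$
This is a maximal surface equation, and $n_1>0$ is the condition that
the surface is spacelike. Maximal submanifolds appeared in
$G_2$-geometry earlier, for semi-flat and adiabatic coassociative
fibrations, in the work of Baraglia \cite{Bar} and Donaldson
\cite{Don}. Our use of invariant forms on $N$ follows Foscolo and
Haskins \cite{FH}. They used the small resolution and the smoothing of
the conifold \cite{CO} to find nearly K\"ahler structures, that is,
$G_2$-cones with this symmetry.

The reduction is described in the second section. In the third we
solve Dirichlet problems for $(**)$ by Bartnik's theory \cite{Bartnik}
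and prove two monotonicity inequalities. All later estimates come from
these inequalities. The fourth section treats the singular orbits, and
in the fifth we pass to the limit.

\section{Description of the invariant $G_2$-structures.}

Let $\Gamma=SU(2)\times SU(2)$. Let $a_i$, $b_i$ be left-invariant
forms on the factors, with $da_1=-a_2\wedge a_3$,
$db_1=-b_2\wedge b_3$ and cyclically. Put $N=\Gamma/U(1)$, where
$U(1)$ is the diagonal circle in the third direction. The forms
$$
\theta=b_3-a_3,\qquad \omega_0=a_1\wedge a_2+b_1\wedge b_2,\qquad
\omega_1=a_1\wedge a_2-b_1\wedge b_2,
$$
$$
\omega_2+i\omega_3=-i(a_1+ia_2)\wedge(b_1-ib_2)
$$
descend to $N$. They satisfy $d\theta=\omega_1$, $d\omega_0=0$ and
$d(\omega_2+i\omega_3)=i\theta\wedge(\omega_2+i\omega_3)$. Also
$-\omega_0^2=\omega_1^2=\omega_2^2=\omega_3^2$, and the other products
of the $\omega_i$ vanish.

On an oriented surface $\Sigma$ take functions $u$, $\rho>0$,
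$\lambda>0$ and a $1$-form $\alpha$ such that
$q=\alpha^2+d\rho^2-du^2$ is positive definite and
$\alpha\wedge d\rho>0$. Write $dA$ and $*$ for the area form and the
Hodge star of $q$, and put
$$
\nu=\lambda^3/3,\qquad \gamma=d\nu/\rho,\qquad
x=\lambda^2/\rho,\qquad y=\rho/\lambda .
$$
Thus $\lambda=xy$ and $\rho=xy^2$. Define $n=(n_0,n_1,n_2)$ by
$n_0\,du=n_1\alpha+n_2\,d\rho$, $n_0=(1+n_1^2+n_2^2)^{1/2}$. With
respect to $q$,
$$
\begin{array}{c}
|\alpha|^2=1+n_1^2,\quad |d\rho|^2=1+n_2^2,\quad |du|^2=n_0^2-1,\quad
\langle\alpha,d\rho\rangle=n_1n_2,\\[2pt]
\alpha\wedge d\rho=n_0\,dA,\qquad du\wedge d\rho=n_1\,dA .
\end{array}\eqno{(1)}
$$
Consider on $\Sigma\times N$ the form
$$
\varphi=\rho\lambda^{-3}dA\wedge\theta+\alpha\wedge\omega_1
+du\wedge\omega_0+d(\rho\,\omega_2).
$$
For an oriented $q$-orthonormal coframe $f^1,f^2$ write
$\alpha\wedge\omega_1+d\rho\wedge\omega_2+du\wedge\omega_0
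=f^1\wedge\tilde\omega_1+f^2\wedge\tilde\omega_2$. Then $\varphi$
takes the standard form
$e^{123}+e^1\wedge\sigma_1+e^2\wedge\sigma_2-e^3\wedge\sigma_3$, where
$$
(e^1,e^2,e^3)=(f^1/\lambda,\,f^2/\lambda,\,y\theta),\qquad
(\sigma_1,\sigma_2,\sigma_3)=\lambda(\tilde\omega_1,\tilde\omega_2,\omega_3).
$$
So $\varphi$ is a $G_2$-structure. Its metric $g$ is $(*)$ with
$g_\Sigma=\lambda^{-2}q$, and its dual $4$-form is
$$
\tfrac12\lambda^2\omega_1^2+y\,({*\alpha}\wedge\theta\wedge\omega_1
+{*d\rho}\wedge\theta\wedge\omega_2+{*du}\wedge\theta\wedge\omega_0)
-\lambda^{-1}dA\wedge\omega_3 .
$$

\vskip0.2cm
{\bf Lemma 1.} {\it The form $\varphi$ is parallel if and only if
$$
*\alpha=\gamma,\qquad d{*\gamma}=\rho\lambda^{-3}dA,\qquad
d(y\,{*du})=0,\qquad d(y\,{*d\rho})=\lambda^{-1}dA. \eqno{(2)}
$$
The solutions with $n_1>0$ are locally the spacelike maximal graphs
$\rho(u,\nu)$ with $\rho_\nu>0$ for the Lorentzian metric
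$$
y\,(du^2+\rho^{-2}d\nu^2-d\rho^2),\qquad \nu,\rho>0. \eqno{(3)}
$$
These graphs are described by $(**)$, and
$(n_0,n_1,n_2)=(1,W,\rho_u)/(\rho\rho_\nu)$.}

\vskip0.2cm
{\bf Proof.} System (2) says that $\varphi$ and its dual form are
closed. If $*\alpha=\gamma$, then $\alpha^2+\gamma^2=(1+n_1^2)q$, so
$h:=du^2+\gamma^2-d\rho^2$ equals $n_1^2q$. The formula for $n$ follows
from (1). Conversely, for a spacelike graph with $\rho_\nu>0$ define
$n$ by this formula, and put $q=h/n_1^2$, $\alpha=-{*\gamma}$. Then
$q=\alpha^2+d\rho^2-du^2$ and $\alpha\wedge d\rho>0$.

The area in the metric (3) is $\int y\,dA_h=\int\lambda^{-1}W\,du\,d\nu$.
Varying $u$, $\nu$ and $\rho$ in the first expression gives
$$
d(y\,{*du})=0,\quad d(\lambda^{-1}{*\gamma})=-\rho\lambda^{-4}dA_h,\quad
d(y\,{*d\rho})=\lambda^{-1}(|\gamma|^2dA-dA_h).
$$
Since $dA_h=n_1^2dA$ and $|\gamma|^2=1+n_1^2$, this is (2). Varying the
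second expression gives $(**)$. $\Box$
\vskip0.2cm

We need three explicit solutions.

1) The graph $\rho=\rho_f(u,\nu)$ defined by $u=u_f:=xy^2-x^3/6$ gives
$$
g=dx^2+x^2(a_1^2+a_2^2)+4dy^2+y^2\textstyle\sum_{i=1}^3(a_i-b_i)^2 .
$$
This is flat $\R^3\oplus\R^4$, with radii $x$ and $2y$. The orbits are
$2$-spheres for $y=0$ and $3$-spheres for $x=0$.

2) For $k>0$ the functions $\rho_k(\nu)$ given by
$\frac12\rho_k^2=\int_0^\lambda t^3(t^2+k^2)^{-1/2}dt$ solve $(**)$.
Their graphs foliate the region $\rho^2<2\nu$.

3) If $u=0$ and $\rho^2=2\nu$, then $n=(1,0,0)$ and $\alpha/\lambda$ is
closed. The metric is locally $\R\times C(N)$, and the radius of the
cone $C(N)$ is $\sqrt{6\lambda}$.

Where $\rho_u>0$ we can regard $u$ as a function of $(\rho,\nu)$. Put
$s=\rho u_\nu$ and $V^2=u_\rho^2-1-s^2$. Equation $(**)$ becomes
$\cS[u]=0$, where
$$
\cS[u]=-(1+s^2)u_{\rho\rho}+2\rho s\,u_\rho u_{\rho\nu}
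-\rho^2(u_\rho^2-1)u_{\nu\nu}+\frac{s^2u_\rho}{\rho}
+\frac{\rho sV^2}{3\nu}. \eqno{(4)}
$$
Now write $u=u_f-\delta(x,y)/4$, $D_x=x\partial_x$, $D_y=y\partial_y$,
and
$$
\sigma=\frac{4y^2}{x^2},\qquad p=\frac{D_x\delta}{x^3},\qquad
m=-\frac{D_y\delta}{x^3},
$$
$$
G=2+p+m,\qquad H=2+p+\frac m2,\qquad \beta=\frac GH,\qquad
E=G^2-\sigma(H^2-2G).
$$
We have $\rho\partial_\rho=D_y-D_x$ and $3\nu\partial_\nu=2D_x-D_y$.
Hence $u_\rho=1+G/\sigma$, $s=-H/\sqrt\sigma$, $V^2=E/\sigma^2$, and
$$
n_0=\frac{\sigma+G}{\sqrt\sigma H},\qquad
n_1=\frac{\sqrt E}{\sqrt\sigma H},\qquad
n_2=\frac{\sqrt\sigma}{H}. \eqno{(5)}
$$
Substitution in (4) gives $2\sigma^2\rho\,\cS[u]=\cP[\delta]$, where
$$
\cP[\delta]=\cA D_xp+\cB(D_yp-D_xm)-\cC D_ym+\sigma Z-2GHm, \eqno{(6)}
$$
$$
\cA=2\sigma(1+m)+\frac{m^2}2,\quad
\cB=\sigma\Big(p-\frac m2\Big)+\frac{(2+p)m}2,\quad
\cC=\frac{(2+p)^2}2-\sigma p,
$$
$$
Z=8G-4H^2-2GH+H^3 .
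$$
The second order part of $x^3\cP$ is
$\cA D_x^2\delta+2\cB D_xD_y\delta+\cC D_y^2\delta$, and
$\cA\cC-\cB^2=\sigma E$. Two special cases of (6) are
$$
\delta=\delta(x):\qquad \cP=\sigma\,\big(2D_xp+p(p^2-4)\big),\eqno{(7)}
$$
$$
\delta=\delta(y):\qquad x^3\cP=2D_y^2\delta+\Lambda D_y\delta,\qquad
\Lambda=8+3m+m^2+\sigma\Big(2m-\frac{m^2}8\Big). \eqno{(8)}
$$

We call a solution $\delta\ge0$ of $\cP[\delta]=0$ with $E>0$
{\it monotone} if $p\ge0$ and $m\ge0$. A monotone solution has
$H\ge2$, so it defines a parallel $G_2$-structure. From now on norms
refer to $g$, and $c,C$ denote positive constants.

\vskip0.2cm
{\bf Lemma 2.} {\it Put $w=(y^3+|u|)^{1/3}$. A monotone solution
satisfies $1\le\beta\le2$ and
$$
\begin{array}{c}
|dy|\le\frac12,\qquad |du|\le x^2+y^2,\qquad
\frac\lambda2\le|d\lambda|^2\le x^2+2y^2,\\[3pt]
x^3+\delta\le Cw^3,\qquad |dw|\le C .
\end{array}\eqno{(9)}
$$
As $\sigma\to\infty$ we have $p=O(1/\sigma)$, $m=O(1/\sqrt\sigma)$ and
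$|dx|=1+O(1/\sqrt\sigma)$.}

\vskip0.2cm
{\bf Proof.} We have $dy=\lambda^{-1}(d\rho-\frac yx\gamma)$,
$dx=y^{-2}(\frac{2y}x\gamma-d\rho)$ and $d\lambda=\gamma/x$. By (1) and
(5),
$$
|dy|^2=\frac{(2+p)^2-2\sigma p}{4H^2},\quad
|dx|^2=\frac{4(1+m)+m^2/\sigma}{H^2},\quad
|d\lambda|^2=y^2(n_0^2-n_2^2),
$$
and $|du|\le\lambda n_0=2y^2/H+\beta x^2/2$. For $d\lambda$ use
$n_0^2-n_2^2=\beta^2/\sigma+2\beta/H\ge1$. The identity
$x^3/6+\delta/4=xy^2-u$ bounds $x$ and $\delta$, and then $dw$. Finally,
$E>0$ reads $\sigma\big(2p+(H-2)^2\big)<G^2\le4H^2$, which gives the last
statement. $\Box$
\vskip0.2cm

\section{Construction of the monotone solutions.}

We use two results of Bartnik \cite[Sections 3 and 4]{Bartnik}.

(B1) Let $S$ be a compact acausal Lipschitz hypersurface with boundary
in a globally hyperbolic spacetime, with relatively compact domain of
dependence. Then $\partial S$ bounds an achronal hypersurface in that
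domain whose interior is smooth, spacelike and maximal.

(B2) Let smooth maximal graphs converge locally uniformly. Then the
convergence is smooth and the limit is spacelike, except on a union of
null geodesics which lie in the limit and have no endpoints in its
interior.

Put $\rho_*=\rho_{1/2}$. Along the curve $\rho=\rho_*(\nu)$ both $x$ and
$y$ increase with $\lambda$, so the curve is a graph $x=X(y)$ with $X$
increasing and $X(0)=1$. For $Y>0$ let
$$
\Omega=\{\rho_*(\nu)<\rho<Y\lambda\}=\{0<y<Y,\ 0<x<X(y)\}.
$$
We call $y=Y$ the top of $\Omega$ and $x=X(y)$ its right side.

\vskip0.2cm
{\bf Lemma 3.} {\it For every $L\ge0$ there is a smooth function
$\delta$ on $\Omega$ with $\cP[\delta]=0$, $E>0$ and $0\le\delta\le L$.
It tends to $L$ on the open right side, and to $0$ on the open top and
on $\{x=0,\ y>0\}$.}

\vskip0.2cm
{\bf Proof.} The function $\rho_0=\max(\rho_f,\rho_*)$ is strictly
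spacelike on $\{\nu>0\}$, so its graph is acausal. Let $(0,\nu_1)$ be
the range of $\nu$ on $\Omega$, and put
$$
u_+(\nu)=u_f(Y\lambda,\nu),\qquad
u_-(\nu)=u_f(\rho_*(\nu),\nu)-L/4,\qquad D=\{u_-<u<u_+\}.
$$
Define $D_\varepsilon$ in the same way for $\varepsilon<\nu<\nu_1$, with
$L$ replaced by a Lipschitz function of $\nu$ with values in $[0,L]$.
We take it to vanish at both ends and to equal $L$ at distance at least
$\varepsilon$ from them. Then $\rho_0=\rho_*$ on the left side of
$D_\varepsilon$ and $\rho_0=Y\lambda$ on the right side. On the bottom
$\rho_0=\rho_f$ is strictly increasing in $u$.

Apply (B1) to the graph of $\rho_0$ over $\overline D_\varepsilon$. To
meet the hypotheses, enlarge the coefficient of $d\nu^2$ for
$\nu<\varepsilon/2$. Also replace $\rho$ in the coefficients of (3) by a
function bounded above and away from $0$, equal to $\rho$ near the
range of the boundary values. The planes $\rho=\mathrm{const}$ remain
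maximal. By the maximum principle the solution $\rho_\varepsilon$
therefore lies where the metric is unchanged.

The level sets of $\delta=4(u_f-u)$ and the graphs of the $\rho_k$ are
maximal. So the strong maximum principle gives $0\le\delta\le L$ on the
graph of $\rho_\varepsilon$, and $\rho_\varepsilon>\rho_*$ in
$D_\varepsilon$. A graph $\rho=c\lambda$ is a strict supersolution of
$(**)$ where it is spacelike. Hence $y$ has no interior maximum, and
$\rho_\varepsilon<Y\lambda$ in $D_\varepsilon$.

It follows that for $h>0$ the inequality
$\rho_\varepsilon(u+h,\nu)>\rho_\varepsilon(u,\nu)$ holds on the boundary
of the common domain of the two sides. Decrease $h$ from a large value,
as in \cite{BN}. A first contact would be interior, which the strong
maximum principle excludes. So $\rho_\varepsilon$ increases in $u$.

Extend $\rho_\varepsilon$ by $\rho_0$ outside $D_\varepsilon$. These
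functions satisfy $\rho_u^2+\rho^2\rho_\nu^2\le1$, so a subsequence
converges to some $\rho\ge\rho_0$ with $\rho=\rho_0$ outside $D$.
Moreover $\rho^2\le2\nu$ for $u\le0$.

Suppose that a null geodesic as in (B2) lies in the graph over $D$.
Since $\rho\le Y\lambda$, it reaches $\partial D$ in the future at a
point with $\nu>0$. There it meets the graph of $\rho_0$ from above.
This is impossible, because $\rho_0$ is strictly spacelike. Hence $\rho$
is smooth and spacelike in $D$.

The function $\rho_u\ge0$ solves the linearized equation and is not
identically zero, so $\rho_u>0$. On each line $\nu=\mathrm{const}$ in
$D$ the function $\rho$ thus increases from $\rho_*$ to $Y\lambda$. This
defines $\delta$ on $\Omega$, with the stated values on the top and on
the right side. If $x\to0$ and $y$ stays away from $0$, then
$\rho^2>2\nu$. Hence $u>0$ and $\delta<4xy^2\to0$. $\Box$
\vskip0.2cm

Extend $\delta$ by zero to $y\ge Y$ and put
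$\delta^*(x,y)=\sup\{\delta(x',y'):\ x'\le x,\ y'\ge y\}$.

\vskip0.2cm
{\bf Lemma 4.} {\it Let $\Omega'$ be $\Omega$, or $\Omega\cap\{x<r\}$
with $r<1$. Let $\delta_1\ge0$ be smooth on $\Omega'$ with
$\cP[\delta_1]\le0$. Suppose that
$\liminf\delta_1\ge\sup_{\Omega'}\delta$ on the open right side of
$\Omega'$. Then $\delta^*\le\delta_1$ on $\Omega'$. In particular,
taking $\delta_1=\delta$, the solution $\delta$ is monotone.}

\vskip0.2cm
{\bf Proof.} Let $z=(x,y)\in\Omega$ and $\delta^*(z)>0$. We first find a
smooth function $\tilde\delta\le\delta^*$ near $z$ such that at $z$
$$
\tilde\delta=\delta^*,\qquad p\ge0,\qquad m\ge0,\qquad E>0,\qquad
\cP[\tilde\delta]\ge0 .
$$
The supremum $\delta^*(z)$ is attained at some $z'=(x',y')\in\Omega$, and
$p,m\ge0$ at $z'$. If $z'=z$, take $\tilde\delta=\delta$. If $x'<x$ and
$y'>y$, take the constant $\delta(z')$.

Suppose that $x'=x$ and $y'>y$. Then $m=0$ and $D_y^2\delta\le0$ at $z'$.
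Restrict $\delta$ to the line through $z'$ with
$d\log y=(\cB/\cA)\,d\log x$, and regard the result as a function
$\tilde\delta$ of $x$ alone. At $z'$,
$$
x^3\cP[\tilde\delta]=(\cB^2/\cA-\cC)\,D_y^2\delta\ge0 .
$$
By (7) the sign of $\cP[\tilde\delta]$ does not depend on $y$. Also $E$
does not decrease when $y$ decreases. So $\tilde\delta$ works at $z$.

Suppose that $x'<x$ and $y'=y$. Then $p=0$ and $D_x^2\delta\le0$ at $z'$.
The line $d\log x=(\cB/\cC)\,d\log y$ gives in the same way a function
$\tilde\delta$ of $y$ alone with $\cP[\tilde\delta]\ge0$ at $z'$. For
this function $m$ is proportional to $x^{-3}$. The condition $E>0$ reads
$\sigma m^2<4(2+m)^2$, and it persists as $x$ increases. Under this
condition
$$
D_x\Lambda=-9m-6m^2+\sigma m(m-10)\le0 .
$$
Since $D_y\tilde\delta\le0$, formula (8) gives $\cP[\tilde\delta]\ge0$ at
$z$.

Now fix $\eta>0$. For $z=(\rho,\nu)$ with $\nu>\eta$ put
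$z_\eta=(\rho,\nu-\eta)$. This point has a smaller $x$, denoted by
$x_\eta$, and a larger $y$. Put $u_1=u_f-\delta_1/4$ and
$u^*=u_f-\delta^*/4$. On $\Omega'\cap\{\nu>\eta\}$ consider
$$
\Phi(z)=u_1(z)-u^*(z_\eta)
=\tfrac16(x_\eta^3-x^3)+\tfrac14\big(\delta^*(z_\eta)-\delta_1(z)\big).
$$
Near the closed top and near $\nu=\eta$ we have $\delta^*(z_\eta)=0$, so
$\Phi<0$. On the right side $\limsup\Phi\le0$ by hypothesis. So if
$\Phi$ is positive somewhere, it has an interior maximum at a point $z$
with $\delta^*(z_\eta)>0$.

Take $\tilde\delta$ for the point $z_\eta$. Put
$\tilde u=u_f-\tilde\delta/4$ and
$\tilde u_\eta(\rho,\nu)=\tilde u(\rho,\nu-\eta)$. Then
$u_1-\tilde u_\eta$ has a local maximum at $z$, and the common gradient
has $V^2>0$ and $s<0$. Only the last term of (4) depends explicitly on
$\nu$. Therefore
$$
0\ge\cS[u_1](z)\ge\cS[\tilde u_\eta](z)
=\cS[\tilde u](z_\eta)+\frac{\rho sV^2}{3}
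\Big(\frac1\nu-\frac1{\nu-\eta}\Big)>0 .
$$
This contradiction shows that $\Phi\le0$. Let $\eta\to0$. $\Box$
\vskip0.2cm

The rescaling $\delta\mapsto r^{-3}\delta(rx,ry)$ preserves monotone
solutions and changes $g$ by a homothety. We use it to normalize the
solutions at the origin.

\vskip0.2cm
{\bf Lemma 5.} {\it For every large power of two $j$ there is a
rescaling $\delta_j$ of a solution from Lemma 3, defined on a domain
$\Omega_j$, with the following properties:

(a) $\liminf w\ge cj$ on the top and on the right side of $\Omega_j$;(b) $\delta_j\le x^4/4$ for $x<1$;

(c) $\delta_j=1/8$ at some points with $x\le3$ and $y$ arbitrarily
small.}

\vskip0.2cm
{\bf Proof.} Take $Y=j$, and put
$\bar\delta(r)=\sup_y\delta(r,y)=\lim_{y\to0}\delta(r,y)$ for $r<1$.
Lemma 4 gives $\delta^L\le\delta^{L'}\le\delta^L+L'-L$ for the solutions
with boundary values $L\le L'$. So $\bar\delta(r)$ is continuous in $L$,
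and it vanishes for $L=0$.

If $\bar\delta(1/j)>j^{-3}/4$ for $L=j^3$, put $r=1/j$ and choose $L$
with $\bar\delta(r)=r^3/4$. Otherwise put $L=j^3$, and let $r$ be the
largest of the numbers $\frac12,\frac14,\dots,\frac1j$ with
$\bar\delta(r)\le r^3/4$. Rescale by $r$.

On the top $y\ge j$, and on the right side $x\ge j$ or $\delta\ge j^3$.
Thus (a) follows from (9). By (7), $\cP[x^4/4]\le0$ for $x<1$, so Lemma
4 gives (b). In both cases there are points with $x\le3$,
$\delta_j>1/8$ and $y$ arbitrarily small. Decreasing $x$ gives (c).
$\Box$
\vskip0.2cm

\section{Smoothness along the singular orbits.}

\vskip0.2cm
{\bf Lemma 6.} {\it Let $\Pi\subset\R^7$ be a linear subspace of
codimension at least $3$, and let $0<\kappa<1$. Let $g$ be a metric on
the unit ball which is smooth and Ricci-flat outside $\Pi$. Suppose that
$C^{-1}\le g\le C$ and $|g(z')-g(z)|\le C|z'-z|^\kappa$ for $z\in\Pi$.
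Then $g$ is smooth in a bi-Lipschitz chart near $0$. The size of the
chart and a curvature bound in it depend only on $C$ and $\kappa$.}

\vskip0.2cm
{\bf Proof.} After a linear change and a rescaling, $g(0)$ is Euclidean
and the H\"older constant is a small number $\varepsilon$. Let
$h=(h^1,\dots,h^7)$ be weakly $g$-harmonic and equal to the identity on
the boundary. Campanato's proof of the Schauder estimate uses only the
oscillation of $g$ about the centre of the balls. So for $z\in\Pi$ near
$0$ there is an affine map $l_z$, close to the identity, such that the
mean of $|dh-dl_z|^2$ over $B(z,r)$ is $O(\varepsilon^2r^{2\kappa})$.

Let $z'\notin\Pi$, let $z$ be the nearest point of $\Pi$, and put
$d=|z'-z|$. On $B(z',d/2)$ the metric is Ricci-flat and $C^0$-close to a
constant one. By \cite{And} its harmonic radius at $z'$ is at least
$cd$. The functions $h^{ik}=g(dh^i,dh^k)$ differ from constants by
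$O(\varepsilon d^\kappa)$ in the mean. The Bochner formula
$\Delta h^{ii}=2|\nabla^2h^i|^2$ and interior estimates then give
$|\nabla^2h|=O(\sqrt\varepsilon\,d^{\kappa/2-1})$ near $z'$.

Consequently the matrix $(h^{ik})$ is H\"older continuous and close to
the identity, and its gradient is in $L^2$. The map $h$ is bi-Lipschitz
on $B(z',cd)$. For points further apart this follows from the closeness
of $h$ to $l_z$. So $h$ is a bi-Lipschitz chart. In it the metric solves
a system $\Delta g^{ik}=Q(g,\partial g)$, with $Q$ quadratic in
$\partial g$, outside a set of zero capacity. It is therefore a
H\"older continuous weak solution everywhere, and elliptic regularity
finishes the proof. $\Box$

\vskip0.2cm
{\bf Lemma 7.} {\it Let $M_j$ be the region $\{w<cj\}$ in the metric
completion of $(\Omega_j\times N,g)$. Then $M_j$ is a smooth manifold
with a parallel $G_2$-structure. The added points form an arc of
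$2$-spheres, a fixed point $o$ and an arc of $3$-spheres, attached as in
flat $\R^7$. For every $R$ there are $\varepsilon,C$, independent of
large $j$, such that $|\Rm|\le C$ on $\{w\le R,\ \lambda\le\varepsilon\}$.}

\vskip0.2cm
{\bf Proof.} By (9) and Lemma 5(a), a Cauchy sequence in this region
converges unless $\lambda\to0$. The functions $u$ and $y$ have limits
along it. There are three cases.

{\it 1. The case $y\to0$, $u\to u_0<0$.} Use the coordinates
$(u,\lambda)$ on a small box $|u-u_0|<\varepsilon$,
$0<\lambda<\varepsilon$. There $C^{-1}\le x\le C$, by (9) and Lemma
5(b). Put $F=x^{-2}$ and $\chi=\rho\rho_\nu$. Then
$\rho=\lambda^2\sqrt F$ and $\chi=2\lambda F+\lambda^2F_\lambda/2$. By (5),
$$
\rho_u=\frac\sigma{\sigma+G}=O(\lambda^2),\qquad
\chi=\frac{\sqrt\sigma H}{\sigma+G}=O(\lambda). \eqno{(10)}
$$
So $F_u$ and $\lambda F_\lambda$ are bounded, and $(**)$ takes the form
$$
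(1-\chi^2)F_{uu}+2\rho_u\chi\sqrt F\,F_{u\lambda}
+F(1-\rho_u^2)\Big(F_{\lambda\lambda}+\frac5\lambda F_\lambda\Big)=O(1).
$$
Regard $\lambda$ as the radius in $\R^6$. This is a uniformly elliptic
equation in $\R\times\R^6$ away from the axis, and $1/\lambda$ is a
supersolution of its homogeneous part. Apply the Krylov--Safonov weak
Harnack inequality \cite[Chapter 9]{GT} to $\pm F+\eta/\lambda$, and let
$\eta\to0$. This bounds $F$ in $C^\kappa$ up to the axis, for some
$\kappa>0$.

On balls of radius $\lambda/2$ the coefficients are now close to
constants. The interior gradient estimate gives
$\lambda F_\lambda=O(\lambda^\kappa)$, and (10) gives
$$
\beta=1+O(\lambda^\kappa). \eqno{(11)}
$$
By (5), both $\lambda n_0$ and $\lambda n_1$ equal
$\beta x^2/2+O(\lambda^2)$, and $n_2=O(\lambda)$. Moreover
$n_0-n_1=(1+n_2^2)/(n_0+n_1)$. Hence, up to a relative error
$O(\lambda^\kappa)$,
$$
g=\frac{4\,du^2}{x^4}+x^2(a_1^2+a_2^2)
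+\frac{4\,d\lambda^2+\lambda^2(\theta^2+b_1^2+b_2^2)}{x^2}.
$$
For constant $x$ this is a smooth metric on the product of a line and an
$\R^4$-bundle over $S^2$. Since $x$ is H\"older continuous, Lemma 6
applies.

{\it 2. The case $x\to0$, $y\to y_0>0$.} By (2) there is a function $v$
with $dv=y\,{*du}$. Lemma 2 and (5) give
$$
|dx|^2=1+O(x),\qquad |dv|^2=y^6+O(x).
$$
Also $\langle dx,dv\rangle=O(x)$, because
$du\wedge dx=O(x)\,dy\wedge dx$. Since $|dy|\le\frac12$, the functions
$(x,v)$ are coordinates on a box $0<x<\varepsilon$,
$|v-v_0|<\varepsilon$, and $y$ is Lipschitz in them. Further,
$$
2\lambda(n_0-n_2)=x^2(1+O(x)),\qquad \lambda n_1=O(x^2),\qquad
\lambda n_0=y^2+O(x).
$$
Express $(*)$ through the forms $a_i$ and $b_i-a_i$. Up to a relative
error $O(x)$ we get
$$
g=dx^2+x^2(a_1^2+a_2^2)+y^{-6}dv^2+y^2\textstyle\sum_{i=1}^3(a_i-b_i)^2 .
$$
For constant $y$ this is a smooth metric on $\R^3\times\R\times S^3$. So
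Lemma 6 applies again.

{\it 3. The case $x,y\to0$.} Rescale $\delta_j$ by $r\to0$, with $j$
arbitrary. By Lemma 5(b) the rescaled solutions tend to $0$. By (B2) the
convergence is smooth in the open quadrant. The first two cases give
uniform estimates near its sides. So the rescaled annuli
$\{r\le x+y\le2r\}$ converge smoothly to a flat annulus.

Thus the completion adds one point $o$, and $|\Rm|=o(r^{-2})$ uniformly
in $j$. Here $r$ is a smooth function comparable to the distance from
$o$, with $|\nabla r|\to1$ and $r\Delta r\to6$. We have
$\Delta|\Rm|\ge-C|\Rm|^2$. Near $o$ the functions $r^{-1/2}$ and $r^{-3}$
are supersolutions of $\Delta+C|\Rm|$. The maximum principle gives
$|\Rm|\le Cr^{-1/2}+\eta r^{-3}$ for every $\eta>0$, so
$|\Rm|\le Cr^{-1/2}$.

An isolated singularity of an Einstein metric with curvature in
$L^{7/2}$ and with these cone-like annuli is an orbifold point
\cite[Section 5]{BKN}. The link is a sphere, so $o$ is a smooth point.
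Volume ratios near $o$ are almost Euclidean, so \cite{And} bounds the
curvature uniformly.

The added set has codimension at least $3$. Hence the parallel form
$\varphi$ extends across it. $\Box$
\vskip0.2cm

\section{The complete metric on $\R^7$.}

We use the following facts about a noncollapsed limit of Ricci-flat
manifolds \cite{CC1,CC2,CN}. The limit is smooth outside a closed set of
Hausdorff codimension at least $4$. The smooth part is connected and
dense, and the convergence on it is smooth. Tangent cones at infinity of
a manifold with Euclidean volume growth are metric cones.

We also need one fact about homogeneous solutions.

\vskip0.2cm
{\bf Lemma 8.} {\it Let $\delta$ be a monotone solution on the whole open
quadrant, homogeneous of degree $3$. If $\beta\to1$ as $\sigma\to0$, then
$\delta=0$.}

\vskip0.2cm
{\bf Proof.} Put $K=2+p-m=2+3\delta/x^3$ and $t=m/K$, and write $'$ for
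$D_y$. Then $K'=-3m$, $G=K(1+2t)$ and $H=K(1+\frac32t)$, so
$1\le\beta<\frac43$. On functions of $\sigma$ we have $D_x=-D_y$, and (6)
becomes
$$
(\cA-2\cB+\cC)\,Kt'=H^3\big(\sigma\Theta-4\beta(\beta-1)\big),\qquad
\Theta=1-\frac{8\beta-2}H+\frac{8\beta}{KH}.
$$
The coefficient of $t'$ is positive, since $E>0$.

By the hypothesis and Lemma 2, $t\to0$ at both ends. Suppose that $t$
has a positive maximum. At that point $\sigma\Theta=4\beta(\beta-1)>0$,
and with this value of $\sigma$ the condition $E>0$ becomes
$$
(K-2\beta)(K-4\beta)>0 .
$$
At the same point $\beta'=0$ and $K'/K=H'/H=-3t$. Differentiating the
equation gives
$$
(\cA-2\cB+\cC)\,Kt''=\frac{2\sigma H^3}{K^2}
\big[(K-2\beta)(K-4\beta)+2(\beta-1)(8\beta-K)\big].
$$
The bracket is clearly positive if $K\le8\beta$. If $K>8\beta$, its first
term exceeds $3K$, so it is again positive. Thus $t''>0$, a
contradiction.

Hence $m=0$, and $p$ is constant. By (7), $p=0$ or $p=2$. For $p=2$ we
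have $E=16-8\sigma$, which is negative for large $\sigma$. So $p=0$ and
$\delta=0$. $\Box$

\vskip0.2cm
{\bf Proof of Theorem 1.} {\it Volume.} Since $|dw|\le C$, the balls
$B(o,R)\subset M_j$ with $R\le c'j$ have compact closure. Follow a
gradient line of $\lambda$ from a point near $o$ for a length $R$. By
(9) it ends at a point where $\lambda\ge cR^2$ and $x,y\le CR$.

On a disc of radius $cR$ about this point in $\Sigma$, the functions
$x$, $y$ and $|d\lambda|$ are comparable to $R$. The level curves of
$\lambda$ are not closed, so they leave the disc. By the coarea formula
the disc has area at least $cR^2$. The orbits over it have volume
comparable to $R^5$. Hence $\mathrm{Vol}\,B(o,R)\ge cR^7$, uniformly in
$j$.

{\it The limit.} A subsequence of $(M_j,o)$ converges to a complete
space $(M,o)$ with an isometric action of $\Gamma$. The functions $u$,
$y$ and $\lambda$ converge, by (9). Points with $\lambda=0$ are smooth by
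Lemma 7.

Near a point with $\lambda>0$ the vector $n$ is bounded, by (5). So the
metric $(*)$ on the $N$-directions is uniformly equivalent to a fixed
one, and the limit orbit has Hausdorff dimension $5$. The singular set is
invariant and has dimension at most $3$, so it misses this orbit.

Thus $M$ is a complete smooth manifold with a parallel $G_2$-structure
and Euclidean volume growth. The convergence is smooth and can be taken
equivariant. The group acts through $SO(4)=\Gamma/\{\pm1\}$.

{\it Topology.} By the Cheeger--Gromoll splitting theorem and the volume
growth, $M$ has one end. Compact parts of the surface $M/\Gamma$ embed
in $M_j/\Gamma$, boundary into boundary. So $M/\Gamma$ is planar and has
no boundary circles. Having one end, it is a closed half-plane.

By Lemma 7 the preimage in $M_j$ of a half-disc centred at $o$ is a
topological ball. Hence $M$ is an increasing union of open balls. By
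\cite{Brown,St} it is diffeomorphic to $\R^7$.

{\it Holonomy.} On the arc of $2$-spheres, $x$ is the radius of the
orbit and $|du|=x^2/2$. By Lemma 5(b),(c) this arc contains, at a
bounded distance from $o$, a point where $u=-x^3/6-1/32$. If $M$ were
flat, $x$ would be the arc length, and $u=-x^3/6$ would hold along the
whole arc. So $M$ is not flat.

If the holonomy group is smaller than $G_2$, then $M$ has a nonzero
parallel vector field \cite{Bryant}. The parallel fields form an
$SO(4)$-invariant subspace of $T_oM=\R^3\oplus\R^4$. If it contains
$\R^4$, then $M$ is flat. If it equals $\R^3$, then $M=\R^3\times M^4$
with $M^4$ Ricci-flat and rotationally symmetric, and again $M$ is flat.
So the holonomy group is $G_2$.

{\it The tangent cone.} Let $M_\infty$ be a tangent cone at infinity. As
above, the set $\{\lambda>0\}\subset M_\infty$ is smooth. It contains all
principal orbits of the smooth part, so it is connected and dense. On it
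(2) and (9) hold, and $n_1,n_2\ge0$.

The action of $\Gamma$ commutes with dilations. So the quotient of this
set has the metric $dr^2+r^2d\tau^2$, where $\tau$ runs over an interval
or a circle, and
$$
u=r^3\hat u(\tau),\quad \rho=r^3\hat\rho(\tau),\quad
\lambda=r^2\hat\lambda(\tau),\quad y=r\hat y(\tau).
$$
With a dot for $d/d\tau$, system (2) gives
$$
(\hat y\dot{\hat u})^{\displaystyle\cdot}+12\hat y\hat u=0,\qquad
(\hat y\dot{\hat\rho})^{\displaystyle\cdot}+12\hat y\hat\rho=\hat\lambda .
\eqno{(12)}
$$
We claim that $u\equiv0$. Suppose not.

By (1), $n_1$ is a nonvanishing multiple of
$\hat y(\hat u\dot{\hat\rho}-\hat\rho\dot{\hat u})$. By (12) the
derivative of this expression is $\hat\lambda\hat u$. At a zero of
$n_1\ge0$ both vanish, so $\hat u=\dot{\hat u}=0$ there. Then $u\equiv0$.
Hence $n_1>0$.

If $n_2$ vanishes somewhere, the strong maximum principle gives
$\rho_u\equiv0$. By homogeneity $\rho^2=c\nu$, which is not a spacelike
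solution of $(**)$. Hence $n_2>0$. Since
$d\rho\wedge d\nu=\rho n_1n_2\,dA$, the function $\sigma$ is strictly
monotone in $\tau$. So $\tau$ runs over an interval, and the cone is
given by a homogeneous monotone solution.

Consider an end $\tau\to0$ of the interval. There $\hat\lambda\to0$, and
there are three possibilities.

1) If $\hat y(0)>0$, then $\sigma\to\infty$.

2) If $\hat y(0)=0$ and $\hat u(0)\ne0$, use
$3|\hat u|\le|du|\le x^2+y^2$ at $r=1$. Together with (9) it bounds $x$
above and below, and $\hat u(0)<0$. So $\sigma\to0$. The proof of (11)
applies and gives $\beta\to1$.

3) If $\hat y(0)=\hat u(0)=0$, then $x,y\le C\tau$ at $r=1$, by (9). The
lower bound for $|d\lambda|$ gives $\hat\lambda\ge c\tau^2$, so $\hat y$
is comparable to $\tau$. Also $\dot{\hat u}=O(\tau^2)$. Integrating (12)
twice gives $|\hat u(\tau)|\le C\tau^2\sup_{[0,\tau]}|\hat u|$. This
forces $u\equiv0$, so this case does not occur.

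As $\sigma$ is strictly monotone, one end is of the first kind and the
other of the second. By Lemma 8, $M_\infty$ is flat $\R^7$. Then $M$ is
flat by the Bishop--Gromov inequality, a contradiction. This proves the
claim.

Since $u\equiv0$, we have $n=(1,0,0)$ and $\gamma=d\rho$. By homogeneity
$\rho^2=2\nu$. This is the third explicit solution of Section 2. The
function $\sqrt{6\lambda}$ and a primitive of $\alpha/\lambda$ are
Euclidean coordinates on the quotient, and $\lambda\to0$ at both ends of
the interval. So the quotient is a half-plane, and
$M_\infty=\R\times C(N)$. $\Box$
\vskip0.2cm

\section{Some further questions.}

The metric of Theorem 1 is obtained as a limit, and we have not shown
that it is unique up to homothety. We also have not determined its rate
of convergence to the cone. We expect that it looks like the product of
a line with the small resolution of the conifold far along the arc of
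$2$-spheres, and with the smoothing far along the arc of $3$-spheres. It
would then realize the conifold transition inside one complete
$G_2$-manifold. Equation $(**)$ can also be posed with other boundary
values on $\nu=0$, which should lead to metrics on other manifolds.

\begin{thebibliography}{99}

\bibitem{And} M.~T.~Anderson, Convergence and rigidity of manifolds under
Ricci curvature bounds, Invent. Math. 102 (1990).

\bibitem{BKN} S.~Bando, A.~Kasue, H.~Nakajima, On a construction of
coordinates at infinity on manifolds with fast curvature decay and
maximal volume growth, Invent. Math. 97 (1989).

\bibitem{Bar} D.~Baraglia, Moduli of coassociative submanifolds and
semi-flat $G_2$-manifolds, J. Geom. Phys. 60 (2010).

\bibitem{Bartnik} R.~Bartnik, Regularity of variational maximal surfaces,
Acta Math. 161 (1988).

\bibitem{BM} Ya.~V.~Bazaikin, E.~G.~Malkovich, The $Spin(7)$-structures
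on complex line bundles and explicit Riemannian metrics with
$SU(4)$-holonomy, arXiv preprint (2010).

\bibitem{BN} H.~Berestycki, L.~Nirenberg, On the method of moving planes
and the sliding method, Bol. Soc. Brasil. Mat. 22 (1991).

\bibitem{Brown} M.~Brown, The monotone union of open $n$-cells is an open
$n$-cell, Proc. Amer. Math. Soc. 12 (1961).

\bibitem{Bryant} R.~Bryant, Metrics with exceptional holonomy, Ann. of
Math. 126 (1987).

\bibitem{BS} R.~Bryant, S.~Salamon, On the construction of some complete
metrics with exceptional holonomy, Duke Math. J. 58 (1989).

\bibitem{CO} P.~Candelas, X.~de la Ossa, Comments on conifolds, Nuclear
Phys. B 342 (1990).

\bibitem{CC1} J.~Cheeger, T.~Colding, Lower bounds on Ricci curvature and
the almost rigidity of warped products, Ann. of Math. 144 (1996).

\bibitem{CC2} J.~Cheeger, T.~Colding, On the structure of spaces with
Ricci curvature bounded below I, II, J. Differential Geom. 46 (1997), 54
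(2000).

\bibitem{CN} J.~Cheeger, A.~Naber, Regularity of Einstein manifolds and
the codimension 4 conjecture, Ann. of Math. 182 (2015).

\bibitem{CR} R.~Conlon, F.~Rochon, New examples of complete Calabi--Yau
metrics on ${\mathbb C}^n$ for $n\ge3$, arXiv:1705.08788.

\bibitem{CGLP} M.~Cveti\v c, G.~Gibbons, H.~L\"u, C.~Pope, New complete
non-compact $Spin(7)$ manifolds, Nuclear Phys. B 620 (2002).

\bibitem{Don} S.~Donaldson, Adiabatic limits of co-associative
Kovalev--Lefschetz fibrations, Progr. Math. 324 (2017).

\bibitem{FH} L.~Foscolo, M.~Haskins, New $G_2$-holonomy cones and exotic
nearly K\"ahler structures on $S^6$ and $S^3\times S^3$, Ann. of Math.
185 (2017).

\bibitem{FHN1} L.~Foscolo, M.~Haskins, J.~Nordstr\"om, Complete
noncompact $G_2$-manifolds from asymptotically conical Calabi--Yau
3-folds, Duke Math. J. 170 (2021).

\bibitem{FHN2} L.~Foscolo, M.~Haskins, J.~Nordstr\"om, Infinitely many
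new families of complete cohomogeneity one $G_2$-manifolds, J. Eur.
Math. Soc. 23 (2021).

\bibitem{FHN3} L.~Foscolo, M.~Haskins, J.~Nordstr\"om, Complete
noncompact $G_2$-manifolds with ALC asymptotics, arXiv:2604.14704.

\bibitem{GRG} G.~Gibbons, P.~Rychenkova, R.~Goto, HyperK\"ahler quotient
construction of BPS monopole moduli spaces, Comm. Math. Phys. 186
(1997).

\bibitem{GT} D.~Gilbarg, N.~Trudinger, Elliptic partial differential
equations of second order, Springer, 2001.

\bibitem{Li} Y.~Li, A new complete Calabi--Yau metric on ${\mathbb C}^3$,
Invent. Math. 217 (2019).

\bibitem{St} J.~Stallings, The piecewise-linear structure of Euclidean
space, Proc. Cambridge Philos. Soc. 58 (1962).

\bibitem{Sz} G.~Sz\'ekelyhidi, Degenerations of ${\mathbb C}^n$ and
Calabi--Yau metrics, arXiv:1706.00357.

\end{thebibliography}

\end{document}
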